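# Cheeger cuts and minimum bisections down to the percolation threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For random geometric graphs in every dimension $d\ge2$, we find the limits of the rescaled Cheeger constant of the giant component, of its Cheeger cuts, and of the rescaled minimum bisection. The graph need only be everywhere supercritical, so the average degree may be bounded. Earlier limit theorems required average degree much larger than $\log n$. The same proof establishes Benjamini's conjecture on the Cheeger constant of supercritical bond percolation in a box, in its original form and in every dimension. We obtain polynomial error bounds for these constants and for the percolation flow constant.

## 1. Introduction

For a finite graph $G$ with vertex set $V$, let $\operatorname{cut}(A)$ be the number of edges between $A$ and $V\setminus A$. The Cheeger constant and the minimum bisection are
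$$h(G)=\min_{0<|A|\le |V|/2}\frac{\operatorname{cut}(A)}{|A|},\qquad b(G)=\min_{|A|=\lfloor |V|/2\rfloor}\operatorname{cut}(A).$$
A minimiser for $h(G)$ is a *Cheeger cut*.

Let $d\geq2$ and let $D\subset\mathbb R^d$ be a bounded connected open set with Lipschitz boundary. Let $\rho$ be a Hölder continuous probability density on $D$ with $\rho_{\min}=\inf\rho>0$. Sample $X_1,X_2,\dots$ independently from $\rho$. The graph $G(n,r)$ joins those pairs among $X_1,\dots,X_n$ at distance at most $r$. Its largest component is $\mathcal C(n,r)$.

### 1.1 Previous results

**Random geometric graphs.** Arias-Castro, Pelletier and Pudlo [2] asked whether Cheeger cuts of $G(n,r)$ recover those of $D$. Following work of García Trillos, Slepčev, von Brecht, Laurent and Bresson [15, 16], Müller and Penrose [20] proved this whenever $r\to0$ and $nr^d/\log n\to\infty$. They also proved a law of large numbers for $b$ in that range. García Trillos, Murray and Thorpe [14] obtained rates on closed manifolds, again in that range.

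The authors of [16, Remarks 1 and 2] ask whether connectivity is what determines consistency, and raise the possibility of results for sparser graphs. For the bisection of sparser graphs, order-of-magnitude results are known [21]; see also [10].

At bounded average degree, there are continuum limits for the Dirichlet energy (Armstrong and Venkatraman [4]) and for the graph metric (Dubin, Gorski and Michelen [11]). For cuts, Braides and Piatnitski [6] proved a qualitative homogenization theorem for the planar Poisson–Delaunay graph.

**Lattice percolation.** Take bond percolation on $\mathbb Z^d$ with $p>p_c$. Let $\mathcal C_N$ be the largest component of the intersection of the infinite cluster with $[-N,N]^d$. Benjamini conjectured that $Nh(\mathcal C_N)$ converges almost surely to a positive constant.

Biskup, Louidor, Procaccia and Rosenthal [5] ($d=2$) and Gold [17] ($d\ge3$) proved this for a modified constant, which also counts edges leaving the box. Dembin [9] treated the anchored isoperimetric profile. Gold [18] proved the original conjecture for $d=2$ and listed $d\ge3$ as an open problem.

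### 1.2 New results

Join points of a Poisson process of intensity $\lambda$ in $\mathbb R^d$ when their distance is at most $1$. Let $\theta(\lambda)$ be the probability that an added point lies in an infinite component, and let $\lambda_c$ be the critical intensity. With $\theta(\infty)=1$, the function $\theta$ is continuous on $(\lambda_c,\infty]$; see [22, Chapter 9].

We construct a continuous nondecreasing *surface tension* $\sigma:(\lambda_c,\infty]\to(0,\infty)$, depending only on $d$, with $\sigma(\infty)=\frac12\int_{|y|\le1}|y_1|\,dy$. For $\lambda\in(\lambda_c/\rho_{\min},\infty]$ and $E\subset D$ of finite perimeter, put
$$P_\lambda(E)=\int_{D\cap\partial^*E}\rho^2\sigma(\lambda\rho)\,d\mathcal H^{d-1},\qquad m_\lambda(E)=\int_E\rho\,\theta(\lambda\rho)\,dx,$$
where $\partial^*E$ is the reduced boundary. Define
$$H_\lambda=\min_{0<|E|<|D|}\frac{P_\lambda(E)}{\min\{m_\lambda(E),m_\lambda(D\setminus E)\}},$$
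$$B_\lambda=\min\{P_\lambda(E): m_\lambda(E)\le\tfrac12,\ m_\lambda(D\setminus E)\le\tfrac12\}.$$

We say that vertex sets $A_n$ *converge to the minimisers* of one of these problems if every subsequence has a further subsequence along which $n^{-1}\sum_{x\in A_n}\delta_x$ converges weakly to the restriction of $m_\lambda$ to a minimiser.

**Theorem 1.**

(a) Fix $\lambda_1>\lambda_c/\rho_{\min}$. There is $\alpha>0$ such that for every $s>0$, uniformly in $\lambda=nr^d\in[\lambda_1,(\log n)^2]$, with probability $1-O(n^{-s})$,
$$\left|\frac{h(\mathcal C(n,r))}{nr^{d+1}}-H_\lambda\right|\le n^{-\alpha},\qquad \left|\frac{b(G(n,r))}{n^2r^{d+1}}-B_\lambda\right|\le n^{-\alpha}.$$

(b) Suppose $r_n\to0$ and $nr_n^d\to\lambda\in(\lambda_c/\rho_{\min},\infty]$. Almost surely, the two ratios in (a) converge to $H_\lambda$ and $B_\lambda$, and the Cheeger cuts of $\mathcal C(n,r_n)$ converge to the minimisers for $H_\lambda$. If $\lambda<\infty$, the intersections of optimal bisections with $\mathcal C(n,r_n)$ converge to the minimisers for $B_\lambda$.

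The theorem of Müller and Penrose [20, Theorems 2.1, 2.2 and 2.4] is statement (b), with $G$ in place of $\mathcal C$, under the assumption $nr_n^d/\log n\to\infty$. We use it for radii with $nr^d$ of order $(\log n)^2$ or larger, and to evaluate $\sigma(\infty)$.

For constant $\rho$, the minimisers for $H_\lambda$ are the classical Cheeger cuts of $D$. So the giant component recovers them throughout the supercritical phase. The threshold cannot be lowered, since below it there is no giant component.

Bisections behave differently, because small components can be put on either side at no cost. For uniform points in the unit square, the isoperimetric profile of the square gives
$$B_\lambda=\sigma(\lambda)\min\Big\{1,\sqrt{\pi\big(1-\tfrac1{2\theta(\lambda)}\big)_+}\Big\}.$$
When $\frac12<\theta(\lambda)<\frac{\pi}{2\pi-2}$, the limiting optimal cut is a quarter circle around a corner.

**Corollary 2 (connectivity suffices).** Let $r_n^*$ be the least $r$ for which $G(n,r)$ is connected. The conclusions of Theorem 1(b) hold with $\lambda=\infty$ for $G(n,r_n^*)$. For any deterministic $r_n\to0$, they hold with $\lambda=\infty$ along those $n$ for which $G(n,r_n)$ is connected.

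For bond percolation, let $\theta(p)$ be the density of the infinite cluster.

**Theorem 3 (Benjamini's conjecture).** Let $d\ge2$, $p>p_c$ and $D=(-1,1)^d$. There are a norm $\tau$ on $\mathbb R^d$ and $\alpha>0$ such that almost surely, for all large $N$,
$$\left|Nh(\mathcal C_N)-\frac1{\theta(p)}\min_{0<|E|<|D|}\frac{\int_{D\cap\partial^*E}\tau(\nu_E)\,d\mathcal H^{d-1}}{\min\{|E|,|D\setminus E|\}}\right|\le N^{-\alpha}.$$
Here $\nu_E$ is the unit normal, and the minimum is positive. Almost surely, for any Cheeger cuts $A_N$, every weak limit point of $N^{-d}\sum_{x\in A_N}\delta_{x/N}$ is $\theta(p)1_E\,dx$ for a minimiser $E$.

Let $Z$ be a cube of side $N$ and any orientation, with an axis in the unit direction $\nu$. Its *boundary vertices* are the lattice points in $Z$ with a lattice neighbour outside $Z$. The hyperplane through the centre normal to $\nu$ splits them into two sets. Let $\operatorname{mc}(Z)$ be the least number of open edges whose removal separates these two sets in $Z$.

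**Theorem 4 (rate for the flow constant).** Let $d\ge2$ and $p>p_c$. There is $\alpha>0$ such that for every $s>0$, uniformly in $Z$, with probability $1-O(N^{-s})$,
$$|N^{1-d}\operatorname{mc}(Z)-\tau(\nu)|\le N^{-\alpha}.$$

Thus $\tau$ is the usual flow constant [17, 25]. In the plane, cuts are dual to paths, for which rates are classical [1]. For $d\ge3$ I know of no earlier rate of convergence to the flow constant.

The exponents are not optimised. Unlike [20], we treat only unweighted graphs and measure volume by counting vertices.

### 1.3 Method

The difficulty is to bound all cuts from below at once. At bounded degree an optimal cut exploits the microscopic randomness, so one cannot replace the graph by its average as in [20]. The energy is not uniformly convex, so the quantitative theory of [3, 4] does not apply either.

We consider the least cost $F(W)$ of a function that approximately follows a prescribed set $W$ in a mesoscopic cube. Superposing translates of the optimisers gives a competitor for the linear boundary problem that defines the surface tension. This bounds $\mathbb EF(W)$ below with the sharp constant, however irregular $W$ is. Talagrand's inequality then makes the bound hold for all $W$ simultaneously.

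The linear boundary problem and the averaging of translates are familiar from convex homogenization [8, 12]. Using concentration to control a deterministic error is in the spirit of [1].

## 2. Setting and local connectivity

A *cell* is a set $z+[0,1)^d$ with $z\in\mathbb Z^d$. A *grid cube* is an open cube with integer corners and sides parallel to the axes. Let $L$ be large and $\Omega=LD$. We treat two models together.

* **(B)** The vertices are the centres of the cells. Nearest-neighbour edges are present independently with probability $p>p_c$. Here $D=(0,1)^d$ and $L$ is an integer.
* **(P)** The vertices form a Poisson process with intensity $\Lambda(x)\in[\lambda_0,C_*(\log L)^2]$, where $\lambda_0>\lambda_c$ and $C_*$ are fixed. Vertices at distance at most $1$ are joined.

In model (B), ignore all references to $\Lambda$. We write $G[U]$ for the graph induced on the vertices in $U$, and
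$$\mathcal E_U(u)=\sum_{xy\in G[U]}|u(x)-u(y)|,$$
summing over the edges on which $u$ is defined.

The positive constants $c,C,\alpha$ may change from line to line, and are uniform in $L$ and in the allowed intensities. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(L^{-s})$ for every $s$. Put
$$K=\exp\sqrt{\log L},$$
and write $X\lesssim Y$ for $X\le K^CY$. Note that $K$ exceeds every power of $\log L$, while $K^C=L^{o(1)}$. Since $C_*$ is arbitrary, our estimates also apply with a fixed positive power of $L$ in place of $L$.

We use standard facts about sets of finite perimeter [19]: compactness, lower semicontinuity, the coarea formula and the relative isoperimetric inequality
$$\min\{|W|,|\Omega\setminus W|\}\le C\operatorname{Per}(W;\Omega)^{d/(d-1)}.$$
In a cube $Q$ of side $s$ we also have $\min\{|W\cap Q|,|Q\setminus W|\}\le Cs\operatorname{Per}(W;Q)$.

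### 2.1 The good event

Call a grid cube of side $s$ *fine* if its induced graph has a *crossing* component, meaning one that comes within distance $1$ of every face, and all other components have diameter less than $s/4$. Our percolation input is the following theorem of Pisztora [24] and Penrose and Pisztora [23]; see also [22, Proposition 10.13].

> In model (B), and in model (P) with constant intensity $\lambda_0$, a grid cube of large side $s$ is fine with probability at least $1-e^{-cs}$.

A *chain* is a sequence of equal grid cubes in which consecutive cubes differ by a unit coordinate translation. In a chain of large fine cubes, consecutive crossing components intersect. Indeed, one of them contains a path of diameter at least $s-4$ in the overlap.

**Lemma 5.** W.o.p. the graph $G[\Omega]$ is *good*, meaning:

1. Every cell contains at most $K$ vertices.
2. One component $\mathcal C$ comes within distance $K$ of every point of $\Omega$. All other components, called *small*, have diameter at most $K$.
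3. Any $x,y\in\mathcal C$ with $|x-y|\le10K$ are joined by a path inside $B(x,K^2)$.

*Proof.* Property 1 is trivial in (B) and is a Poisson tail bound in (P). Let $k=\lceil(\log L)^2\rceil$.

In (B), w.o.p. all grid cubes of side $k$ in $\Omega$ are fine. Suppose the component of $x$ has diameter greater than $K$. Then $x$ belongs to the crossing component of any such cube containing $\Omega\cap(x+[-k/3,k/3]^d)$. Chains now give properties 2 and 3.

In (P) we must handle the boundary and the variable intensity. We use two standard properties of bounded connected Lipschitz domains.

* (L1) For some $c<1/2$, every ball $B$ of radius at most $cL$ admits unit vectors $\zeta_1,\dots,\zeta_d$ with $\max_i|\zeta_i\cdot x|\ge c|x|$ for all $x$, and with $B(y+s\zeta_i,cs)\subset\Omega$ for $y\in B\cap\Omega$ and $0<s<cL$.
* (L2) Call a grid cube of side $k$ *deep* if its distance from $\Omega^c$ is at least $C_0k$. If $C_0$ is large, any two deep cubes at distance $s$ are joined by a chain in $\Omega$ of diameter at most $C(s+k)$.

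Thin the process to intensity $\lambda_0$, obtaining a subgraph $G_0$. W.o.p. all grid cubes of side $k$ in $\Omega$ are fine for $G_0$. Let the *core* be the union of the crossing $G_0$-components of the deep cubes. Every point of $\Omega$ is within $Ck$ of the core. Core vertices at distance $s$ are joined by a path of diameter at most $C(s+k)$. It therefore suffices to show that w.o.p. every vertex in a component of diameter greater than $K$ is joined to the core within distance $CK$.

*Anchoring.* Fix a ball $B=B(z,2K)$ meeting $\Omega$, with $z\in\mathbb Z^d$, and one of its directions $\zeta$. Put $\ell=C_1k$ with $C_1$ large. For $y\in B\cap\Omega$ let
$$\Gamma(y)=\bigcup_{0<s\le\ell}B(y+s\zeta,cs)\subset\Omega.$$
Call $y$ *anchored* if points of $G_0$ in $\Gamma(y)$ join it to $B(y+\ell\zeta,k/10)$. The end of such a path has diameter at least $k/4$ inside a deep cube. So anchored vertices are joined to the core.

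For fixed $y$, the probability of being anchored is at least $K^{-1/2}$. To see this, let $k'=\lceil(\log\log L)^2\rceil$. Take a chain of $O(\ell)$ cubes of side $k'$ along the axis of $\Gamma(y)$, from distance $Ck'$ to distance $\ell$. With probability at least $1/2$ they are all fine, in which case a $G_0$-path in $\Gamma(y)$ joins the first cube to the last.

We can also join $y$ to every point of the first cube by requiring a point of $G_0$ in each of $O(k'^d)$ balls of small fixed radius in $\Gamma(y)$. This event and the existence of the path are both increasing. Harris's inequality gives probability at least $\frac12e^{-Ck'^d}\ge K^{-1/2}$.

*Sweeping.* We adapt the slab argument of [7]. Reveal the points of $\Omega$, together with their membership of $G_0$, in increasing order of the height $x\cdot\zeta$. Fix $l\le L$, let $x$ be the $l$-th point revealed in $B$, and put $s_i=x\cdot\zeta+3\ell i$.

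Let $y_i$ be the first point of $B$ with height in $(s_i,s_i+1]$ that, when revealed, is joined to $x$ through revealed points of $B$. If the component of $x$ in $G[B\cap\Omega]$ reaches above height $s_i$, then $y_i$ exists: consider the first vertex above $s_i$ on a path from $x$.

The height of $y_i$ is a stopping time. The cone $\Gamma(y_i)$ lies above this height and below $s_{i+1}$. By the strong Markov property,
$$\mathbb P(y_1,\dots,y_J\text{ exist and none is anchored})\le(1-K^{-1/2})^J.$$
For $J=\lfloor cK/(7\ell)\rfloor$ this is smaller than every power of $1/L$. Take a union bound over $B$, $\zeta$ and $l$. By property 1, this covers every starting point $x$.

A vertex whose component has diameter greater than $K$ lies on a path of diameter greater than $K/2$ inside some $B$. The heights along this path range over at least $cK/2$ for some $\zeta$. Applying the above to the lowest vertex of the path finishes the proof. ∎

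Apply the lemma to concentric grid cubes of sides $3^iL$, $i\geq0$. W.o.p. they are all good, and then their components $\mathcal C$ are nested. Hence, in (B) and in (P) with constant intensity,
$$\text{w.o.p. the component }\mathcal C\text{ of a grid cube of side }L\text{ lies in an infinite component.}\tag{2.1}$$

### 2.2 Extending cuts to the continuum

Assume $G[\Omega]$ is good. For each cell meeting $\Omega$, choose a vertex of $\mathcal C$ within distance $K$ of it. For $u:\mathcal C\to\mathbb R$, let $\bar u:\Omega\to\mathbb R$ take on each cell the value of $u$ at the chosen vertex.

For $A\subset\mathcal C$, define $\bar A\subset\Omega$ by $1_{\bar A}=\overline{1_A}$. Let $\tilde A$ be the union of $A$ with all small components contained in $\bar A$. The sets $A$ and $\tilde A$ have the same cut edges.

Suppose $x\in\Omega$ is farther than $2K^2$ from every cut edge. By property 3, $1_A$ is constant on $\mathcal C\cap B(x,5K)$. So $1_{\bar A}$ takes that constant value on $\Omega\cap B(x,3K)$. If $x$ is a vertex, $1_{\tilde A}(x)$ has the same value. Therefore
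$$\begin{gathered}\text{every point of }\Omega\cap\partial\bar A,\text{ and every vertex where }1_{\tilde A}\ne1_{\bar A},\\ \text{is within }2K^2\text{ of a cut edge.}\end{gathered}\tag{2.2}$$

In particular, $\operatorname{Per}(\bar A;\Omega)\lesssim\operatorname{cut}(A)$. Since $|B(x,1)\cap\Omega|\ge c$, the same observation gives $|A|\lesssim|\bar A|+\operatorname{cut}(A)$, and likewise for $\mathcal C\setminus A$. The relative isoperimetric inequality yields
$$\min\{|A|,|\mathcal C\setminus A|\}\lesssim\operatorname{cut}(A)^{d/(d-1)}.\tag{2.3}$$

## 3. A sharp local inequality

In this section $\Lambda$ is constant. For a cube $Q$ and $\xi\in\mathbb R^d$, let
$$\mu(Q,\xi)=\min\{\mathcal E_Q(u):u(x)=\xi\cdot x\text{ at all vertices within distance 1 of }\partial Q\},$$
$$\tau_M(\xi)=\tau_M(\Lambda;\xi)=M^{-d}\,\mathbb E\mu((0,M)^d,\xi),\qquad M\in\mathbb N.$$
Then $\tau_M$ is a seminorm, is nondecreasing in $\Lambda$, and satisfies $\tau_M(\xi)\le C\Lambda^2|\xi|$.

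Fix a smooth even function $\psi\ge0$, supported in $B(0,1/2)$, with integral $1$. Write $\psi_t=t^{-d}\psi(\cdot/t)$. Set
$$j=\lfloor L^{1/10}\rfloor,\quad R=j^5,\quad Q=(-R,R)^d,\quad \varphi=\psi(\cdot/R),\quad\kappa=\|\nabla\varphi\|_\infty\le C/R.$$
For an edge $xy$, put $\varphi_{xy}=\frac12(\varphi(x)+\varphi(y))$.

For a union of cells $W\subset Q$, define $\xi(W)=-\int_W\nabla\varphi$ and
$$F(W)=\min_{0\le u\le1}\sum_{xy\in G[Q]}\Big[\varphi_{xy}|u(x)-u(y)|+\frac\kappa2\big(|u-1_W|(x)+|u-1_W|(y)\big)\Big].$$
Adding vertices or edges can only increase $F(W)$. Taking $u=0$ shows that $F(W)$ is at most $\kappa$ times the number of edges. So $F(W)\lesssim R^{d-1}$, both in $L^2(\mathbb P)$ and whenever $G[Q]$ is good.

A subscript $z\in\mathbb Z^d$ on $Q$, $\varphi$, $\xi$ or $F$ means that the cube and the weight are translated by $z$.

**Lemma 6 (averaging).** For every deterministic $W$ and every $M\ge jR$,
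$$\tau_M(\xi(W))\le\mathbb EF(W)+K^CR^{d-1}/j.$$

*Proof.* Write $\xi=\xi(W)$ and $w_z=1_{W+z}$. Let $u_z$ be a minimiser for $F_z(W+z)$, which has the same law as $F(W)$. Define
$$\chi=\sum_{z\in\mathbb Z^d}\varphi_zu_z,\qquad\text{so that}\qquad 0\le\chi\le CR^d.$$
For an edge $xy$, the discrete product rule gives
$$\chi(y)-\chi(x)=\sum_z(\varphi_z)_{xy}\big(u_z(y)-u_z(x)\big)+\sum_z\big(\varphi_z(y)-\varphi_z(x)\big)\frac{u_z(x)+u_z(y)}2 .$$
Only those $z$ with $x,y\in Q_z$ contribute.

As $z$ varies, $x-z$ visits each cell once, and so does $y-z$. Since $W$ is a union of cells and $|\nabla^2\varphi|\le CR^{-2}$, a Riemann sum estimate gives
$$\sum_z\big(\varphi_z(y)-\varphi_z(x)\big)\frac{w_z(x)+w_z(y)}2=-\xi\cdot(y-x)+O(R^{d-2}).$$
Subtract the two identities and use $|\varphi_z(y)-\varphi_z(x)|\le\kappa$. We obtain
$$|\xi\cdot(y-x)+\chi(y)-\chi(x)|\le\sum_z\big(\text{contribution of }xy\text{ to }F_z(W+z)\big)+CR^{d-2}.$$

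Sum this over the edges in $(0,M)^d$. At most $(M+2R+1)^d$ values of $z$ occur. To make $\xi\cdot x+\chi(x)$ admissible for $\mu$, replace $\chi$ by $0$ within distance $1$ of the boundary. This costs at most $CR^d$ for each affected edge, and the expected number of these is $\lesssim M^{d-1}$. Hence
$$\tau_M(\xi)\le(1+CR/M)\,\mathbb EF(W)+K^C(R^{d-2}+R^d/M).$$
Now use $\mathbb EF(W)\lesssim R^{d-1}$ and $M\ge jR$. ∎

Let $\mathcal G$ be the event that $G[Q]$ is good, as in Lemma 5 at scale $2R$. It holds w.o.p. The value of $K$ at that scale is smaller than ours, and we use the same letter for it in the next proof.

**Lemma 7 (concentration).** For every deterministic $W$,
$$\mathbb P\big(\mathcal G,\ F(W)<\mathbb EF(W)-R^{d-1}/j\big)\le 8\exp(-K^{-C}R^{d-1}/j^2).$$

*Proof.* The configuration is a family of independent variables indexed by the cells of $Q$. In (B), we assign each edge to the cell of one of its endpoints. Regard $F=F(W)$ as a function of the configuration.

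Let $\omega,\omega'\in\mathcal G$ differ on a set $I$ of cells, and let $u$ be a minimiser for $\omega$. For $x\in Q$, let $u^*(x)$ be the value of $u$ at a nearest vertex of $\mathcal C(\omega)$. Thus $u^*=u$ on $\mathcal C(\omega)$.

Define $u'$ on the vertices of $\omega'$ as follows. Put $u'=u^*$ in the cells of $I$, and on every small component of $\omega$ that comes within distance $1$ of a cell of $I$. Put $u'=u$ elsewhere. Every edge $xy$ of $\omega'$ is then of at least one of two types:

* it is an edge of $\omega$, and $u'=u$ at both ends;
* it lies within $2K$ of a cell of $I$, and $u'=u^*$ at both ends.

For the second type, property 3 gives an $\omega$-path in $B(x,2K^2)$ between the vertices that define $u^*(x)$ and $u^*(y)$. On this ball $\varphi$ varies by at most $CK^2\kappa$. So the contribution of $xy$ is at most
$$CK^2\kappa+\sum_{x'y'\text{ on the path}}\varphi_{x'y'}|u(x')-u(y')|.$$
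Using property 1 for $\omega'$, we obtain
$$F(\omega')\le F(\omega)+\sum_{q\in I}a_q(\omega),\qquad a_q(\omega)=K^C\Big(\kappa+\sum_{\substack{xy\in\omega\\ \operatorname{dist}(xy,q)\le3K^2}}\varphi_{xy}|u(x)-u(y)|\Big).\tag{3.1}$$
Here $\max_qa_q\lesssim1$ and $\sum_qa_q\lesssim R^{d-1}+F(\omega)\lesssim R^{d-1}$. Hence $\sum_qa_q^2\le\Sigma^2:=K^CR^{d-1}$.

Talagrand's convex distance inequality [26, Theorem 4.1.1] states that, on a product space,
$$\mathbb P(\mathcal A)\,\mathbb P(d_T(\cdot,\mathcal A)\ge t)\le e^{-t^2/4},\qquad d_T(\omega,\mathcal A)=\sup_{|a|_2\le1}\inf_{\omega'\in\mathcal A}\sum_{q:\,\omega_q\ne\omega'_q}a_q .$$
Take $\mathcal A=\mathcal G\cap\{F\ge s+t\}$. By (3.1),
$$\mathbb P(\mathcal G,F\le s)\,\mathbb P(\mathcal G,F\ge s+t)\le e^{-t^2/(4\Sigma^2)}.$$

Let $f$ be a median of $F$ conditional on $\mathcal G$. Since $\mathbb P(\mathcal G)\geq1/2$, we get
$$\mathbb P(\mathcal G,|F-f|\ge t)\le8e^{-t^2/(4\Sigma^2)}.$$
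By Cauchy–Schwarz, $\mathbb E[F;\mathcal G^c]\le1$. So $\mathbb EF\le f+C\Sigma+1\le f+R^{d-1}/(2j)$. Take $t=R^{d-1}/(2j)$. ∎

**Proposition 8.** W.o.p., for all $M\ge L^{3/5}$ and all unions of cells $W\subset Q$,
$$\tau_M(\xi(W))\le F(W)+K^CL^{-1/(10d)}\operatorname{Per}(W;Q).$$

*Proof.* Divide $Q$ into $(2j)^d$ blocks of side $R/j$. There are $2^{(2j)^d}$ unions of blocks, while $R^{d-1}/j^2=j^{5d-7}\ge j^{d+1}$. Also $jR\le L^{3/5}$. By Lemmas 6 and 7 and a union bound, w.o.p.
$$\tau_M(\xi(W'))\le F(W')+K^CR^{d-1}/j$$
for all unions of blocks $W'$ and all $M\ge L^{3/5}$.

Given $W$, write $\Pi=\operatorname{Per}(W;Q)$. Let $W'$ be the union of the blocks that $W$ at least half fills. Then $|W\triangle W'|\le C(R/j)\Pi$. On $\mathcal G$, both $|F(W)-F(W')|$ and $|\xi(W)-\xi(W')|$ are $\lesssim\kappa|W\triangle W'|\le C\Pi/j$. Thus
$$\tau_M(\xi(W))\le F(W)+K^C(R^{d-1}+\Pi)/j.$$
If $\Pi\ge j^{-(d-1)/d}R^{d-1}$, the error is $\lesssim j^{-1/d}\Pi$, as required.

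Otherwise, $\int\nabla\varphi=0$ and the relative isoperimetric inequality give
$$|\xi(W)|\le\kappa\min\{|W|,|Q\setminus W|\}\le CR^{-1}\Pi^{d/(d-1)}\le Cj^{-1/d}\Pi .$$
The claim then holds because $F\ge0$. ∎

## 4. The surface tension

Put $\delta=1/(11d)$, and let $U^+$ denote the open $2\sqrt dR$-neighbourhood of a set $U$. We allow variable intensity again, and write $\Lambda_-(x)$ for the infimum of $\Lambda$ on $B(x,2\sqrt dR)$.

**Proposition 9.** W.o.p. the following holds for all $u:\mathcal C\to\mathbb R$, all $M\ge L^{3/5}$ and all open $U$ with $U^+\subset\Omega$. The function $v=\bar u*\psi_R$ satisfies
$$\int_U\tau_M(\Lambda_-(x);\nabla v(x))\,dx\le(1+L^{-\delta})\,\mathcal E_{U^+}(u),\qquad \int_U|\nabla v|\lesssim\mathcal E_{U^+}(u).$$

*Proof.* We have $\mathcal E_{U^+}(u)=\int\mathcal E_{U^+}(1_{\{u>s\}})\,ds$. Both left sides are seminorms in $u$ that vanish on constants. So it suffices to treat $u=1_A$. The second inequality then follows from (2.2).

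Let $z$ range over the integer points whose cell meets $U$. Thin the process in $Q_z$ to the constant intensity $\inf_{Q_z}\Lambda$ and apply Proposition 8. Undoing the thinning only increases $F_z$. A union bound makes the resulting inequality hold for all $Q_z\subset\Omega$ at once.

We have $\nabla v(z)=R^{-d}\xi_z(\bar A\cap Q_z)$. On the cell of $z$ we have $|\nabla^2v|\le CR^{-d-1}\operatorname{Per}(\bar A;Q_z)$. So the first integral is at most
$$R^{-d}\sum_z\Big[F_z(\bar A\cap Q_z)+K^CL^{-1/(10d)}\operatorname{Per}(\bar A;Q_z)\Big].$$

Test each $F_z$ with $1_{\tilde A}$. Since $\sum_z\varphi_z\le R^d(1+C/R)$, the gradient terms contribute at most $(1+C/R)\mathcal E_{U^+}(1_A)$.

Each point lies in at most $CR^d$ of the cubes $Q_z$. By (2.2), the terms containing $\kappa$ therefore contribute $\lesssim R^{-1}\mathcal E_{U^+}(1_A)$, and the perimeter terms contribute $\lesssim L^{-1/(10d)}\mathcal E_{U^+}(1_A)$. ∎

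**Proposition 10.** For constant intensity, the limit $\tau(\Lambda;\xi)=\lim_N\tau_N(\Lambda;\xi)$ exists and has the following properties.

1. For large $N$ and $\lambda_0\le\Lambda\le C_*(\log N)^2$, we have $|\tau_N(\xi)-\tau(\xi)|\le N^{-\delta/2}|\xi|$.
2. We have $\tau(\xi)\ge c|\xi|$. In particular $\tau$ is a norm.
3. For each $\beta>0$ there is $\alpha>0$ such that allowed intensities with $|\Lambda-\Lambda'|\le L^{-\beta}$ satisfy $|\tau(\Lambda;\xi)-\tau(\Lambda';\xi)|\le L^{-\alpha}|\xi|$.
4. In (P), $\tau(\Lambda;\xi)=\Lambda^2\sigma(\Lambda)|\xi|$, where $\sigma$ is positive, bounded, continuous and nondecreasing on $(\lambda_c,\infty)$.

*Proof.* Let $|\xi|=1$, $\Omega=(-N,2N)^d$ and $L=3N$. Take a minimiser for $\mu=\mu((0,N)^d,\xi)$, extend it by $\xi\cdot x$, and let $u$ be its restriction to $\mathcal C$. Let $U=(-2R,N+2R)^d$. On the good event,
$$\mathcal E_{U^+}(u)\le\mu+K^CRN^{d-1}.$$
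On $\partial U$ we have $|v(x)-\xi\cdot x|\le2K$. Hence $\int_U\nabla v=|U|\xi+O(KN^{d-1})$.

By Proposition 9 and Jensen's inequality, w.o.p. we have, for all $M\ge N/2$,
$$N^d\tau_M(\xi)\le(1+L^{-\delta})\mu+K^CRN^{d-1},\qquad N^d\lesssim\mu .$$
Taking expectations gives
$$\tau_M(\xi)\le\tau_N(\xi)+K^CN^{-\delta},\qquad\tau_N(\xi)\ge K^{-C}.$$

For $N\le M\le2N$, the first inequality also applies with $M$ and $N$ exchanged. So $|\tau_M(\xi)-\tau_N(\xi)|\le N^{-\delta+o(1)}$. Summing over dyadic scales proves that the limit exists, and proves part 1.

For part 2, take $\Lambda=\lambda_0$ and fix $N$ so large that $K^{-C}>N^{-\delta/2}$. Then use monotonicity in $\Lambda$.

For part 3, let $\Lambda\le\Lambda'$. The two processes can be coupled to agree in $(0,N)^d$ except with probability $N^d(\Lambda'-\Lambda)$. By Cauchy–Schwarz,
$$|\tau_N(\Lambda';\xi)-\tau_N(\Lambda;\xi)|\le C\Lambda'^2\big(N^d(\Lambda'-\Lambda)\big)^{1/2}.$$
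Choose $N=\lceil L^{\beta/(2d)}\rceil$ and apply part 1. This also proves continuity in $\Lambda$.

For part 4, let $O$ be a rotation. Fill a large cube rotated by $O$ with disjoint grid cubes of side $M$, up to a boundary layer. Use minimisers in these cubes and $\xi\cdot x$ elsewhere. Rotation invariance of the process gives
$$\tau(O^{-1}\xi)\le\tau_M(\xi)+C\Lambda^2/M.$$
Letting $M\to\infty$ shows that $\tau$ is isotropic.

Finally, retain each point with probability $s$ and restrict a minimiser to the retained points. This gives $\tau(s\Lambda;\xi)\le s^2\tau(\Lambda;\xi)$, so $\sigma$ is nondecreasing. It is bounded because $\tau\le C\Lambda^2|\xi|$. ∎

Letting $M\to\infty$, Proposition 9 also holds with $\tau$ in place of $\tau_M$.

## 5. Comparing discrete and continuum cuts

From now on, in (P) we take $\Lambda(x)=\lambda\rho(x/L)$ on $\Omega$. For $x\in D$ put
$$T(x,\xi)=\tau(\lambda\rho(x);\xi),\qquad\vartheta(x)=\lambda\rho(x)\,\theta(\lambda\rho(x)).$$
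In (B), put $T(x,\xi)=\tau(\xi)$ and $\vartheta=\theta(p)$. In both models,
$$c|\xi|\le T(x,\xi)\le C(\log L)^4|\xi|,\qquad c\le\vartheta\le C(\log L)^2.\tag{5.1}$$
Since $\rho$ is Hölder continuous, Proposition 10 gives
$$T(x,\xi)\le(1+L^{-\alpha})T(y,\xi)\qquad\text{when }|x-y|\le CL^{-1/8}.\tag{5.2}$$

Define
$$P(E)=\int_{D\cap\partial^*E}T(x,\nu_E)\,d\mathcal H^{d-1},\qquad m(E)=\int_E\vartheta .$$
For $A\subset\mathcal C$ and $E\subset D$, let
$$\Delta(A,E)=\sup\Big\{\Big|L^{-d}\sum_{x\in A}f(x/L)-\int_Ef\vartheta\Big|:\ |f|\le1,\ \operatorname{Lip}f\le1\Big\}.$$

**Lemma 11.** W.o.p., for all $A\subset\mathcal C$,
$$\Delta(A,\bar A/L)\le L^{-\alpha}\big(1+L^{1-d}\operatorname{cut}(A)\big).$$
In particular, $\big|L^{-d}|\mathcal C|-m(D)\big|\le L^{-\alpha}$.

*Proof.* Tile space by grid cubes of side $R$, and keep the tiles farther than $2K$ from $\Omega^c$. We first show that w.o.p. every kept tile $S$ satisfies
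$$|\mathcal C\cap S|=\int_S\vartheta(x/L)\,dx+O(L^{-\alpha}R^d).\tag{5.3}$$

Call a vertex *far-reaching* if it is connected to a vertex at distance greater than $K$. On the good event, these are exactly the vertices of $\mathcal C$. The numbers of far-reaching vertices in the cells, truncated at $K$, split into $O(K^d)$ families of independent variables. By Hoeffding's inequality, their sum over $S$ is w.o.p. within $K^CR^{d/2}$ of its mean. The truncation changes the mean negligibly.

In (P), compute the mean by the Mecke formula. Freezing the intensity on $B(x,K+1)$ at the value $\Lambda(x)$ changes the probability that $x$ is far-reaching by at most $L^{-\alpha}$. In the homogeneous models, (2.1) and Cauchy–Schwarz show that this probability is $\theta+O(1/L)$. This proves (5.3).

Now let $W$ be the union of the kept tiles that $\bar A$ at least half fills. Then $\bar A\triangle W$ meets at most $CR(\operatorname{Per}(\bar A;\Omega)+L^{d-1})$ cells. By (2.2),
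$$|\bar A\triangle W|+|A\triangle(\mathcal C\cap W)|\lesssim R(\operatorname{cut}(A)+L^{d-1}).$$
Apply (5.3) to the tiles of $W$. On each of them $f(\cdot/L)$ varies by at most $CR/L$, and $R\le\sqrt L$. ∎

We need a mollifier that does not see $\partial D$. The construction is standard; see [13].

Cover $\overline D$ by finitely many small balls, with directions $\zeta_i$ satisfying the rescaled (L1) on the doubled balls. Take a subordinate smooth partition of unity $\eta_i$. For $x\in D$, $|w|<c$ and small $t$, the successive steps $t\eta_i(x)(\zeta_i+w)$ starting from $x$ all stay in $D$. So a suitable multiple $X$ of $\sum_i\eta_i\zeta_i$ satisfies, for small $t>0$,
$$B(\Phi_t(x),2\sqrt d\,t)\subset D\quad(x\in D),\qquad\text{where }\Phi_t(x)=x+tX(x).$$
The map $\Phi_t$ is a diffeomorphism of $\mathbb R^d$ with derivative $I+O(t)$.

For $E\subset D$, define $g_{E,t}=(1_E*\psi_t)\circ\Phi_t$. Then
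$$\|g_{E,t}-1_E\|_{L^1(D)}\le Ct\operatorname{Per}(E;D).\tag{5.4}$$
Indeed, for a smooth function in place of $1_E$, integrate its gradient along the segments $x+s(X(x)+w)$, where $0\le s\le t$ and $|w|\le1/2$. These segments lie in $D$, and the maps $x\mapsto x+s(X(x)+w)$ have Jacobian $1+O(t)$. The general case follows by approximation.

**Proposition 12.**

(a) W.o.p., for every $A\subset\mathcal C$ with $\operatorname{cut}(A)\le KL^{d-1}$, there is $E\subset D$ with
$$P(E)\le L^{1-d}\operatorname{cut}(A)+L^{-\alpha},\qquad\Delta(A,E)\le L^{-\alpha}.$$

(b) For each deterministic $E\subset D$ with $P(E)\le K$, w.o.p. (uniformly in $E$) there is $A\subset\mathcal C$ with
$$L^{1-d}\operatorname{cut}(A)\le P(E)+L^{-\alpha},\qquad\Delta(A,E)\le L^{-\alpha}.$$

*Proof of (a).* Put $t=R/L$, $W=\bar A/L$ and $g=g_{W,t}$. Then $g(x)=v(L\Phi_t(x))$, where $v=1_{\bar A}*\psi_R$. Apply Proposition 9 with $U=L\Phi_t(D)$. Changing variables and using (5.1) and (5.2), we get
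$$\int_DT(x,\nabla g)\le(1+L^{-\alpha})L^{1-d}\operatorname{cut}(A).$$
By (2.2) and (5.4), $\|g-1_W\|_{L^1(D)}\lesssim L^{-1/2}$.

Let $\varepsilon=L^{-1/16}$. By the coarea formula, there is $s\in(\varepsilon,1-\varepsilon)$ such that $E=D\cap\{g>s\}$ satisfies
$$P(E)\le(1-2\varepsilon)^{-1}\int_DT(x,\nabla g).$$
Also $|E\triangle W|\le\varepsilon^{-1}\|g-1_W\|_{L^1(D)}$. Lemma 11 completes the proof.

*Proof of (b).* Put $t=L^{-1/8}$ and $g=g_{E,t}$. By convexity of $T(x,\cdot)$, together with (5.1) and (5.2),
$$T(x,\nabla g(x))\le(1+L^{-\alpha})\int_{D\cap\partial^*E}\psi_t(\Phi_t(x)-y)\,T(y,\nu_E(y))\,d\mathcal H^{d-1}(y).$$
Integrating gives $\int_DT(x,\nabla g)\le P(E)+L^{-\alpha}$. The function $g_L=g(\cdot/L)$ satisfies $|\nabla g_L|\le CL^{-7/8}$ and $|\nabla^2g_L|\le CL^{-7/4}$.

Tile space by grid cubes of side $M=\lceil L^{1/4}\rceil$. For each tile $S\subset\Omega$, let $\xi_S$ be the value of $\nabla g_L$ at its centre. Write a minimiser for $\mu(S,\xi_S)$ as $\xi_S\cdot x+\chi_S(x)$. Truncating the minimiser to the range of $\xi_S\cdot x$ on $S$, we may assume $|\chi_S|\le\sqrt dM|\xi_S|$. Extend $\chi_S$ by zero and set
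$$u=g_L+\sum_S\chi_S .$$

On an edge inside a tile, replacing $g_L$ by its linearisation costs at most $CML^{-7/4}$. On every other edge, all the $\chi_S$ vanish at both ends. There are $\lesssim L^d/M+ML^{d-1}$ such edges, and each costs at most $CL^{-7/8}$. So on the good event,
$$\mathcal E_\Omega(u)\le\sum_S\mu(S,\xi_S)+K^CL^{d-9/8}.$$

The summands are independent, and on the good event each is $\lesssim M^dL^{-7/8}$. Truncate them at this bound. By Hoeffding's inequality, the sum w.o.p. exceeds $\sum_S\mathbb E\mu(S,\xi_S)$ by at most
$$K^CL^{d-7/8}(M/L)^{d/2}\le L^{d-3/2}.$$
By monotonicity, $\mathbb E\mu(S,\xi_S)\le M^d\tau_M(\sup_S\Lambda;\xi_S)$. Proposition 10, (5.2) and a Riemann sum estimate now give, w.o.p.,
$$L^{1-d}\mathcal E_\Omega(u)\le P(E)+L^{-\alpha}.$$

By the discrete coarea formula, there is $s\in(\varepsilon,1-\varepsilon)$ such that $A=\mathcal C\cap\{u>s\}$ has $\operatorname{cut}(A)\le(1-2\varepsilon)^{-1}\mathcal E_\Omega(u)$.

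Finally, $\bar A=\{\bar u>s\}$ and $|\bar u-g_L|\le CL^{-5/8}$. With (5.4), this gives $|(\bar A/L)\triangle E|\lesssim\varepsilon^{-1}L^{-1/8}=L^{-1/16}$. Apply Lemma 11. ∎

## 6. Proofs of the main results

### 6.1 The Cheeger constant

Let
$$\mathfrak h=\inf_E\frac{P(E)}{\min\{m(E),m(D\setminus E)\}}.$$
Testing with a half-space gives $\mathfrak h\le C(\log L)^4$. By (5.1) and the relative isoperimetric inequality, $\mathfrak h>0$, and every near-minimiser has $\min\{m(E),m(D\setminus E)\}\ge K^{-C}$. So a minimiser exists, by compactness and lower semicontinuity. It has $P(E)\le C(\log L)^6\le K$.

Applying Proposition 12(b) to this minimiser, and Lemma 11 to $\mathcal C$, gives $Lh(\mathcal C)\le\mathfrak h+L^{-\alpha}$ w.o.p.

Now let $A$ be any Cheeger cut of $\mathcal C$. Then
$$\operatorname{cut}(A)\le C(\log L)^4|A|/L\le KL^{d-1}.$$
By (2.3), $|A|\lesssim(|A|/L)^{d/(d-1)}$, and therefore $|A|\ge K^{-C}L^d$. The set $E$ given by Proposition 12(a) satisfies
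$$\min\{m(E),m(D\setminus E)\}\ge L^{-d}|A|-2L^{-\alpha}.$$
After decreasing $\alpha$, its ratio is thus at most $Lh(\mathcal C)+L^{-\alpha}$. We have proved that w.o.p.
$$|Lh(\mathcal C)-\mathfrak h|\le L^{-\alpha}.\tag{6.1}$$
Moreover, every Cheeger cut is within $\Delta$-distance $L^{-\alpha}$ of a set whose ratio is at most $\mathfrak h+2L^{-\alpha}$.

**Proof of Theorem 3.** Take $L=2N+1$ in model (B). By (2.1), w.o.p. $\mathcal C_N$ is $\mathcal C$, up to translation. Rescaling (6.1) and applying Borel–Cantelli gives the estimate.

The sets attached to the Cheeger cuts form a minimising sequence for the continuum problem. Their perimeters are bounded, and their volumes stay away from $0$ and $|D|$. Every subsequence therefore has a further subsequence converging in $L^1$ to a minimiser. Since $\Delta\to0$, the statement about limit points follows. ∎

### 6.2 The minimum bisection

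Work in (P), and let $V$ be the vertex set of $G[\Omega]$. W.o.p. $L^{-d}|V|=\lambda+O(L^{-1/2})$. Note that $m(D)\le\lambda$. Let
$$\mathfrak b=\min\{P(E):m(E)\le\lambda/2,\ m(D\setminus E)\le\lambda/2\}.$$
The minimum is attained, and testing with a half-space gives $\mathfrak b\le C(\log L)^4$.

*Upper bound.* Apply Proposition 12(b) to a minimiser. With $\varepsilon=L^{-\alpha}$ for a small $\alpha$, we get $A\subset\mathcal C$ such that
$$L^{1-d}\operatorname{cut}(A)\le\mathfrak b+\varepsilon,\qquad\max\{|A|,|\mathcal C\setminus A|\}\le|V|/2+\varepsilon L^d.$$
Add small components to $A$ one at a time. Each has at most $K^C$ vertices and creates no cut edge. At some stage the size of the set is within $\varepsilon L^d$ of $|V|/2$.

By pigeonhole, some cube of side $C\varepsilon^{1/d}L$ contains more than $\varepsilon L^d+1$ vertices of the larger side. Move these vertices to the other side, in order of their first coordinate, until the partition is a bisection. Every new cut edge meets the boundary of the cube or one cross-section of it. So there are $\lesssim\varepsilon^{(d-1)/d}L^{d-1}$ new cut edges.

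*Lower bound.* Let $A$ be the intersection of an optimal bisection with $\mathcal C$. By the upper bound, Proposition 12(a) applies. It gives a set $E$ with $P(E)\le L^{1-d}b(G[\Omega])+L^{-\alpha}$ that violates the constraints by at most $L^{-\alpha}$.

Such a violation can be repaired. Suppose, say, that $m(E)=\lambda/2+\eta$ with $\eta>0$. Some cube of side $C\eta^{1/d}$ contains at least $\eta$ of the $m$-mass of $E$. Remove from $E$ a subcube containing exactly $\eta$ of that mass. The new set is admissible, because $m(D)\le\lambda$. The value of $P$ increases by at most $C\eta^{(d-1)/d}\sup_{x,|\nu|=1}T(x,\nu)$.

Consequently, w.o.p.,
$$|L^{1-d}b(G[\Omega])-\mathfrak b|\le L^{-\alpha}.\tag{6.2}$$
Moreover, every such $A$ is within $\Delta$-distance $L^{-\alpha}$ of an admissible set with $P\le\mathfrak b+2L^{-\alpha}$.

### 6.3 Proof of Theorem 1

Take $L=1/r$, $\lambda=nr^d$ and $\lambda_0=\lambda_1\rho_{\min}$. In the range of part (a), $\log L\sim d^{-1}\log n$, so the intensity $\lambda\rho(\cdot/L)$ is allowed in (P).

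The number of points in $\Omega$ is Poisson with mean $n$. It equals $n$ with probability at least $cn^{-1/2}$. Conditionally on this event, $G[\Omega]$ is a dilation of $G(n,r)$. So every w.o.p. statement transfers to $G(n,r)$.

We have $P=\lambda^2P_\lambda$ and $m=\lambda m_\lambda$. Hence $\mathfrak h=\lambda H_\lambda$ and $\mathfrak b=\lambda^2B_\lambda$, and (6.1) and (6.2) give part (a).

The limit of the rescaled Cheeger constant in [20] is positive. So almost surely, for large $n$, the graph is connected when $nr^d=\frac12(\log n)^2$, and hence at all larger radii. Now take uniform points in the unit cube with $nr^d=(\log n)^2$. Comparing part (a) with [20], and using the monotonicity of $\sigma$, gives
$$\lim_{\lambda\to\infty}\sigma(\lambda)=\frac12\int_{|y|\le1}|y_1|\,dy.$$
Thus $\sigma$ is continuous on $(\lambda_c,\infty]$ with the stated value at infinity.

For part (b), write $\lambda_n=nr_n^d$. The indices with $\lambda_n>(\log n)^2$ are covered by [20]. Along the remaining indices, the conclusions of Sections 6.1 and 6.2 hold almost surely for large $n$, by Borel–Cantelli.

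The weights defining $P_{\lambda_n}$ and $m_{\lambda_n}$ converge uniformly to those defining $P_\lambda$ and $m_\lambda$. The limiting weights are continuous and bounded away from zero. Hence $H_{\lambda_n}\to H_\lambda$. The repair step of Section 6.2, applied to these normalised weights, gives $B_{\lambda_n}\to B_\lambda$.

The continuum sets attached to the discrete optimisers have bounded perimeter and are asymptotically optimal for the limiting problem. Compactness and lower semicontinuity give the convergence of the optimisers, as in the proof of Theorem 3. ∎

### 6.4 Proof of Corollary 2

For each fixed large $\lambda=nr^d$, Lemma 11 gives $|\mathcal C(n,r)|/n\to m_\lambda(D)<1$ almost surely. Hence $n(r_n^*)^d\to\infty$. We saw above that eventually $n(r_n^*)^d\le\frac12(\log n)^2$.

By a union bound, almost surely for large $n$, the conclusions of Sections 6.1 and 6.2 hold simultaneously for all $r\in n^{-7}\mathbb Z$ in the range of Theorem 1(a).

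The probability that two distinct pairs of sample points have distances differing by at most $n^{-7}$ is $O(n^{-3})$. So eventually $G(n,r_n^*)=G(n,r_n')$, where $r'_n$ is $r_n^*$ rounded up to $n^{-7}\mathbb Z$. The limiting argument of Section 6.3 is deterministic, so it applies to $r_n'$.

For deterministic $r_n$, we have $nr_n^d\to\infty$ along the indices where the graph is connected. The same argument applies along those indices. ∎

### 6.5 Proof of Theorem 4

Write $x\cdot\nu$ for the height above the centre of $Z$. Then $\operatorname{mc}(Z)$ is the least cut in $G[Z]$ of a set that agrees with $\{x\cdot\nu>0\}$ on the boundary vertices. Choose a grid cube $\Omega$, of side $L$ comparable to $N$, that contains the $N$-neighbourhood of $Z$.

*Lower bound.* Extend an optimal set by the half-space outside $Z$, and let $A$ be its intersection with $\mathcal C$. Let $U$ be the cube of side $N+4R$ with the same centre and axes as $Z$. Then
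$$\mathcal E_{U^+}(1_A)\le\operatorname{mc}(Z)+CRN^{d-2}.$$
On $\partial U$, the function $v=1_{\bar A}*\psi_R$ equals $1_{\{x\cdot\nu>0\}}$ outside a set of area $CRN^{d-2}$. So $\int_U\nabla v=N^{d-1}\nu+O(RN^{d-2})$. Proposition 9 and Jensen's inequality give, w.o.p.,
$$\operatorname{mc}(Z)\ge N^{d-1}(\tau(\nu)-N^{-\alpha}).$$

*Upper bound.* Let $Y=Z\cap\{|x\cdot\nu|<\sqrt N\}$ and $M=\lceil N^{1/4}\rceil$. As in the proof of Proposition 12(b), put $u=x\cdot\nu+\sum_S\chi_S$. The sum is now over the tiles of side $M$ contained in $Y$, with $\xi_S=\nu$.

There are $O(N^{d-3/4})$ edges of $G[Y]$ that are not inside a tile. Hoeffding's inequality and Proposition 10 give, w.o.p.,
$$\mathcal E_Y(u)\le2N^{d-1/2}(\tau(\nu)+N^{-\alpha}).$$

Since $|u-x\cdot\nu|\le\sqrt dM$, all cut edges of $\{u>s\}$ in $Z$ lie in $Y$ when $|s|\le\sqrt N-CM$. By the coarea formula, one of these level sets has at most $N^{d-1}(\tau(\nu)+N^{-\alpha})$ cut edges. It disagrees with the half-space at only $O(N^{d-3/2})$ boundary vertices. Correcting these costs $O(N^{d-3/2})$ edges. ∎

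## References

1. K. S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, *Ann. Probab.* 25 (1997).
2. E. Arias-Castro, B. Pelletier, P. Pudlo, The normalized graph cut and Cheeger constant: from discrete to continuous, *Adv. Appl. Probab.* 44 (2012).
3. S. Armstrong, C. Smart, Quantitative stochastic homogenization of convex integral functionals, arXiv:1406.0996.
4. S. Armstrong, R. Venkatraman, Quantitative homogenization and large-scale regularity of Poisson point clouds, arXiv:2309.12900.
5. M. Biskup, O. Louidor, E. B. Procaccia, R. Rosenthal, Isoperimetry in two-dimensional percolation, *Comm. Pure Appl. Math.* 68 (2015).
6. A. Braides, A. Piatnitski, Homogenization of ferromagnetic energies on Poisson random sets in the plane, *Arch. Ration. Mech. Anal.* 243 (2022).
7. J. T. Chayes, L. Chayes, C. M. Newman, Bernoulli percolation above threshold: an invasion percolation analysis, *Ann. Probab.* 15 (1987).
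8. G. Dal Maso, L. Modica, Nonlinear stochastic homogenization and ergodic theory, *J. Reine Angew. Math.* 368 (1986).
9. B. Dembin, Existence of the anchored isoperimetric profile in supercritical bond percolation in dimension two and higher, arXiv:1810.11239.
10. J. Díaz, M. D. Penrose, J. Petit, M. Serna, Approximating layout problems on random geometric graphs, *J. Algorithms* 39 (2001).
11. K. Dubin, C. Gorski, M. Michelen, The geometry of the giant component of random geometric graphs, arXiv:2606.01627.
12. M. Duerinckx, A. Gloria, Stochastic homogenization of nonconvex unbounded integral functionals with convex growth, arXiv:1507.05000.
13. A. Ern, J.-L. Guermond, Mollification in strongly Lipschitz domains with application to continuous and discrete de Rham complexes, *Comput. Methods Appl. Math.* 16 (2016).
14. N. García Trillos, R. Murray, M. Thorpe, From graph cuts to isoperimetric inequalities: convergence rates of Cheeger cuts on data clouds, arXiv:2004.09304.
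15. N. García Trillos, D. Slepčev, Continuum limit of total variation on point clouds, *Arch. Ration. Mech. Anal.* 220 (2016).
16. N. García Trillos, D. Slepčev, J. von Brecht, T. Laurent, X. Bresson, Consistency of Cheeger and ratio graph cuts, arXiv:1411.6590.
17. J. Gold, Isoperimetry in supercritical bond percolation in dimensions three and higher, arXiv:1602.05598.
18. J. Gold, Intrinsic isoperimetry of the giant component of supercritical bond percolation in dimension two, arXiv:1611.00351.
19. F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge University Press, 2012.
20. T. Müller, M. D. Penrose, Optimal Cheeger cuts and bisections of random geometric graphs, arXiv:1805.08669.
21. M. D. Penrose, Vertex ordering and partitioning problems for random spatial graphs, *Ann. Appl. Probab.* 10 (2000).
22. M. D. Penrose, *Random Geometric Graphs*, Oxford University Press, 2003.
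23. M. D. Penrose, A. Pisztora, Large deviations for discrete and continuous percolation, *Adv. Appl. Probab.* 28 (1996).
24. A. Pisztora, Surface order large deviations for Ising, Potts and percolation models, *Probab. Theory Related Fields* 104 (1996).
25. R. Rossignol, M. Théret, Lower large deviations and laws of large numbers for maximal flows through a box in first passage percolation, *Ann. Inst. Henri Poincaré Probab. Stat.* 46 (2010).
26. M. Talagrand, Concentration of measure and isoperimetric inequalities in product spaces, *Publ. Math. IHÉS* 81 (1995).
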